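# Finiteness uniform in the depth for smooth representations of p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a finite extension of $\mathbb Q_p$. We prove that the normalized characters $|D|^{1/2}\Theta_\pi$ of all irreducible tempered representations of $G$ are bounded by one constant. It follows that Bernstein's uniform admissibility theorem holds with the optimal exponent. We also prove that every symmetric space of $G$ has bounded multiplicities. There is no hypothesis on $p$, and no construction of supercuspidal representations is used. The common source of these results is a version of Bernstein's theorem for characters of compact open subgroups of arbitrarily large depth. For characters, it is combined with a version of Howe's finiteness theorem that has no support condition.

## 1 Introduction

**1.1** *The problem.* Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, let $\mathbf G$ be a connected reductive $F$-group, and put $G=\mathbf G(F)$. Bernstein's finiteness theorems concern a fixed compact open subgroup $K$. The Hecke algebra of $K$ is noetherian, and $\dim\pi^K$ is bounded as $\pi$ runs through the irreducible smooth representations [Be].

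Dat [Da] set out to make this theory independent of the coefficients. For linear groups, and for classical groups with $p\ne2$, he proved noetherianity over noetherian $\mathbb Z[1/p]$-algebras. He also bounded the support of cuspidal functions of level $K$ independently of the ring. Noetherianity is now known for all groups [DHKM]. These results leave uncontrolled the dependence on $K$, that is, on the depth of the representations.

Real groups satisfy finiteness theorems with no such parameter. The normalized characters of the discrete series are uniformly bounded, and so are the multiplicities of a symmetric space (see [KO]). The proofs use differential equations. For $p$-adic groups the closest results that I know are the following.

- Harish-Chandra [HC2] proved that $|D|^{1/2}\Theta_\pi$ is locally bounded, with a bound depending on $\pi$. Kim, Shin and Templier [KST] conjectured that $\Theta_\pi(g)/\deg\pi\to0$ when the formal degree grows, and obtained a power saving for tame supercuspidal representations. Szumowicz [Sz] bounded $\Theta_\pi(g)$ for fixed regular $g$ and compactly induced supercuspidal $\pi$.
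- The optimal uniform bound for vectors fixed by congruence subgroups is known for $GL_n$ [MS]. For general groups, Glazer, Lapid, Mao and Shusterman [GLMS] recently bounded the support of supercuspidal matrix coefficients linearly in the level, and deduced estimates for Hecke algebras.
- Delorme [De] proved that the multiplicities of a symmetric space are finite. Aizenbud and Avni [AA] proved uniform bounds for finite and compact groups, where the problem for $p$-adic groups is also raised.

**1.2** *Main theorems.* Representations are smooth and complex, and $D$ is the Weyl discriminant.

**Theorem 1.3.** *There is a constant $C$, depending only on $G$, such that*
$$|D(g)|^{1/2}\,|\Theta_\pi(g)|\le C$$
*in each of the following cases:*

*i) $\pi$ is irreducible with unitary central character, and $g$ is regular semisimple and compact modulo the center;*

*ii) $\pi$ is irreducible and tempered, and $g$ is regular semisimple.*

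In particular $\Theta_\pi(g)/\deg\pi=O(1/\deg\pi)$ for all discrete series and every regular semisimple $g$. Let $K_n$ be the principal congruence subgroups for some embedding of $\mathbf G$ in $GL_N$.

**Corollary 1.4.** *There is $C$ such that, for every irreducible $\pi$ and every $n\ge1$,*
$$\dim\pi^{K_n}\le C\,q^{\,n(\dim\mathbf G-\operatorname{rk}\mathbf G)/2}.$$

Here $\operatorname{rk}$ is the absolute rank. For quasi-split groups the principal series show that the exponent is optimal.

**Theorem 1.5.** *Let $\vartheta$ be an $F$-involution of $\mathbf G$, let $H=(\mathbf G^\vartheta)^\circ(F)$, and let $\chi$ be a smooth character of $H$. Then $\dim\operatorname{Hom}_H(\pi,\chi)$ is bounded as $\pi$ runs through the irreducible representations of $G$.*

The main ingredient is Theorem 3.2. To an element $z$ of a Cartan subalgebra we attach a character of a compact open subgroup, of the shape used by Howe and Yu [Yu]. Its multiplicity in an irreducible representation is bounded independently of $z$. The groups are taken smaller than those of type theory by a bounded amount. This removes the difficulties caused by small $p$, and Bernstein's argument with commuting matrices tolerates the loss.

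The proofs use compactness, so the constants are not effective. Fields of positive characteristic and non-symmetric spherical spaces are not treated.

**1.6** *Organization of the article.* Section 2 studies sequences tending to infinity in a Cartan subalgebra, and Section 3 proves Theorem 3.2. Section 4 shows that an invariant distribution is determined near $0$ by its Fourier coefficients close to the Cartan subalgebras, and compares it with orbital integrals. The method descends from Howe [Ho1], and the resulting expansion is analogous to that of Kim and Murnaghan [KM] for tame representations. Section 5 proves 1.3 and 1.4. Section 6 proves 1.5 and uses only Sections 2 and 3.

**1.7** *Notation.* By restriction of scalars we assume $F=\mathbb Q_p$, except in the proof of 1.4. Fix $\mathbf G\subset GL_N$. Eigenvalues and the sup norm on the Lie algebra $\mathfrak g$ refer to this embedding, and $L_0$ is the unit ball of $\mathfrak g$. We write $gX$ for the adjoint action.

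The form $B(X,Y)=\operatorname{tr}XY$ is nondegenerate on $\mathfrak g$. Fix a character $\psi$ of $F$ with kernel $\mathbb Z_p$ and put $\psi_\xi(X)=\psi(B(\xi,X))$. The dual $\Lambda^*$ of a lattice $\Lambda$ is taken inside the span of $\Lambda$. Haar measures come from the self-dual measures on Lie algebras.

Let $\mathcal S$ be the union of a finite set of representatives of the conjugacy classes of Cartan subalgebras. Put
$$\delta(\xi)=\operatorname{dist}(\xi,\mathcal S),\qquad d(\xi)=\prod_\lambda\max(1,|\lambda|),$$
where $\lambda$ runs through the eigenvalues of $\operatorname{ad}\xi$. Write $\xi\approx_C\xi'$ if every eigenvalue of either element is within $C$ of an eigenvalue of the other. This is an equivalence relation, and its classes are invariant under conjugation.

For regular semisimple $X\in\mathfrak g$ with centralizer $T$, put $\mu_X(f)=|D(X)|^{1/2}\int_{G/T}f(gX)\,dg$. Let $\hat\mu_X(Y)=\int\psi_\xi(Y)\,d\mu_X(\xi)$ be its Fourier transform, in the sense of distributions. We use the following theorems of Harish-Chandra [HC1, HC2].

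- **(H1)** The distributions $\Theta_\pi$ and $\hat\mu_X$ are locally integrable functions, locally constant on the regular set. Their products with $|D|^{1/2}$ are locally bounded, and $|D|^{-1/2}$ is locally integrable.
- **(H2)** For $f\in C_c^\infty(\mathfrak g)$, the number $\mu_X(f)$ is bounded in $X$.
- **(H3)** If $\mu_X(f)=0$ for all $X$, then every invariant distribution vanishes on $f$.

We also use two elementary facts. By Hensel's lemma, a power series map $\mathrm{id}+\phi$ on a lattice $\Lambda$, where $\phi$ has coefficients in $p\Lambda$, is a measure-preserving bijection. If $\exp$ converges on $\Lambda$ and $[\Lambda,\Lambda]\subset p^2\Lambda$, then $\exp\Lambda$ is a compact group and $\exp$ preserves measure. Moreover $\log(\exp X\exp Y)-X-Y$ has coefficients in $p^{-1}[\Lambda,\Lambda]$, and each of its monomials involves both variables.

Uniform bounds will be proved by contradiction, using sequences. We pass to subsequences without changing notation, and assertions about sequences are meant for large $n$.

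## 2 Separated sequences

Let $\mathbf M$ be the centralizer of an $F$-torus of $\mathbf G$, let $\mathfrak z$ be the center of $\mathfrak m$, and put $\mathfrak q=\mathfrak m^\perp$. Group the weights $\alpha$ of $\mathfrak z$ on $\mathfrak q$ into orbits $o$ under Galois conjugation and change of sign. This gives an $M$-stable orthogonal decomposition $\mathfrak g=\mathfrak m\oplus\bigoplus_o\mathfrak q_o$. A lattice is *split* if it is a direct sum of lattices in these summands.

Suppose $z_n\in\mathfrak z$ and $|\alpha(z_n)|\to\infty$ for all these weights. Let $\Delta_n$ be the identity on $\mathfrak m$ and multiplication by $p^r$ on $\mathfrak q_o$, where
$$p^{2r-2}<|\alpha(z_n)|\le p^{2r}\qquad(\alpha\in o).$$
The operator $\Delta_n$ is self-adjoint, commutes with $M$, and tends to $0$ on $\mathfrak q$. The operator $I_n=\operatorname{ad}(z_n)\Delta_n^2$ on $\mathfrak q$ is bounded and has bounded inverse.

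**Definition 2.1.** The pair $(M,(z_n))$ is a *separated sequence* if, in addition, $I_n$ converges to a limit $I$.

The case $M=G$ is allowed. We put $d_n=|\det(\operatorname{ad}z_n|\mathfrak q)|$, so that $d_n\asymp|\det\Delta_n|^{-2}$.

**Lemma 2.2.** *The bracket $[X,Y]_n=\Delta_n^{-1}[\Delta_nX,\Delta_nY]$ equals $[X,Y]$ if $X\in\mathfrak m$, and tends to $0$ on $\mathfrak q\times\mathfrak q$. The linear form $\zeta_n(X)=B(z_n,\Delta_nX)$ satisfies $\zeta_n([X,Y]_n)=B(I_nX_{\mathfrak q},Y)$.*

*Proof.* The component $\mathfrak q_o\times\mathfrak q_{o'}\to\mathfrak q_{o''}$ of the bracket is multiplied by $p^{r+r'-r''}$. If it is nonzero, a weight in $o''$ is a sum of weights in $o$ and $o'$, so $r''\le\max(r,r')$. The component in $\mathfrak m$ is multiplied by $p^{r+r'}$. The other assertions follow from the definitions and the invariance of $B$. ∎

Thus $\zeta_n$ is bounded on commutators, although it need not be bounded itself. In the next lemma, convergence means that the coefficients of the power series converge uniformly on every lattice.

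**Lemma 2.3.** *Let $\beta\in\mathfrak m$ and $y,v\in\mathfrak q$.*

*i) Define $y_n(v)\in\mathfrak q$ by $[y_n(v),z_n]=v$. The maps $\beta+v\mapsto\exp(y_n(v))(z_n+\beta)-z_n$ converge to the identity.*

*ii) The maps $\Psi_n(y,\beta)=\Delta_n\big(\exp(\Delta_ny)(z_n+\beta)-z_n\big)$ converge to the polynomial isomorphism*
$$\Psi(y,\beta)=\beta-\tfrac12[y,Iy]_{\mathfrak m}-Iy.$$

*In both cases, the image of a given compact open set equals its image under the limit map for large $n$.*

*Proof.* Part i) follows by expanding the exponential, since the linear maps $y_n$ tend to $0$.

For ii), put $A_n(y)=\Delta_n\operatorname{ad}(\Delta_ny)\Delta_n^{-1}$. Then
$$\Psi_n(y,\beta)=e^{A_n(y)}\beta-\sum_{k\ge1}\frac1{k!}A_n(y)^{k-1}I_ny.$$
The operator $-A_n(y)$ is adjoint to $[y,\cdot]_n$. By 2.2, $A_n(y)$ therefore tends to the operator that kills $\mathfrak m$ and sends $v\in\mathfrak q$ to $[y,v]_{\mathfrak m}$. A product of two such operators is zero, which gives the convergence. The last assertion is Hensel's lemma. ∎

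In particular, if $v_n\in\mathfrak g$ is bounded, then $z_n+\Delta_n^{-1}v_n$ is conjugate, by an element tending to $1$, to $z_n+\beta_n$ with $\beta_n\in\mathfrak m$ bounded. Since $\beta_n$ commutes with $z_n$, we get $z_n+\Delta_n^{-1}v_n\approx_Cz_n$ for some fixed $C$.

**Lemma 2.4.** *Let $\mathfrak t$ be a Cartan subalgebra.*

*i) If $\xi_n$ stays at bounded distance from $\mathfrak t$, then along a subsequence $\xi_n=z_n+O(1)$ for a separated sequence with $z_n\in\mathfrak t\subset\mathfrak m$. Moreover $d(\xi_n)\asymp d_n$.*

*ii) Given $R$, for all large $C$ every ball of radius $R$ meeting $\mathfrak t$ lies in one class of $\approx_C$. The number of these balls in a class is bounded in terms of $R$ and $C$.*

*Proof.* i) We may assume $\xi_n\in\mathfrak t$, and that each root is either bounded on the sequence or tends to infinity. The bounded roots form a Galois-stable Levi subsystem, which defines $\mathbf M$. Take for $z_n$ the projection of $\xi_n$ to $\mathfrak z$ along $[\mathfrak m,\mathfrak m]$. The estimate for $d$, and its stability under bounded perturbations, follow from 2.3 i).

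ii) The first assertion follows from i) and the remark preceding the lemma. An element of $\mathfrak t$ is determined by its $N$ weights, and within one class each weight lies in one of $N$ discs of radius $C$. This gives the second assertion. ∎

**Lemma 2.5.** *Let $(M,(z_n))$ and $(M',(z'_n))$ be separated sequences. Suppose that $g_n(z_n+\beta_n)=z'_n+\beta'_n$, with $g_n\in G$ and with $\beta_n\in\mathfrak m$, $\beta'_n\in\mathfrak m'$ bounded.*

*i) Along a subsequence, $g_n\in gM$ for a fixed $g$, and $gz_n-z'_n$ is bounded.*

*ii) If the two separated sequences coincide, then $g_n\in M$ for large $n$.*

*Proof.* The eigenvalues of $\operatorname{ad}(z_n+\beta_n)$ are bounded on $\mathfrak m$ and tend to infinity on $\mathfrak q$. Hence $g_n\mathfrak m=\mathfrak m'$. Since $M$ has finite index in the normalizer of $\mathfrak m$, we may assume $g_n\in gM$. Projecting to the center of $\mathfrak m'$ gives i).

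In case ii), $g$ acts on $\mathfrak z$ with finite order. The average of $z_n$ under this action is fixed by $g$ and lies at bounded distance from $z_n$. Its centralizer in $\mathbf G$ is connected, since the characteristic is zero, and has Lie algebra $\mathfrak m$. So $g\in M$. This applies to every subsequence, which proves ii). ∎

## 3 Uniform admissibility

**3.1** *Definitions and statements.* Fix a separated sequence. A split lattice $\Lambda=\Lambda_{\mathfrak m}\oplus\Lambda_{\mathfrak q}$ is *small* if, for large $n$, the exponential converges on $\Delta_n\Lambda$ and
$$[\Lambda,\Lambda]_n\subset p^2\Lambda,\qquad \zeta_n([\Lambda,\Lambda]_n)\subset p\mathbb Z_p.$$
By 2.2, $p^j\Lambda$ is small for every split $\Lambda$ and all large $j$. For small $\Lambda$, the set $J_n=\exp(\Delta_n\Lambda)$ is a compact open subgroup and $\chi_n=\psi_{z_n}\circ\log$ is a character of it. Let $e_n$ be the idempotent projecting onto the $\chi_n$-eigenspace.

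**Theorem 3.2.** *There is $C$ such that $\dim e_n\pi\le C$ for all large $n$ and all irreducible $\pi$.*

**Lemma 3.3.** *Let $e_n$ and $e'_n$ come from two separated sequences and small lattices $\Lambda$, $\Lambda'$. If $e'_nge_n\ne0$, then $g(z_n+\Delta_n^{-1}\Lambda^*)$ meets $z'_n+\Delta_n'^{-1}\Lambda'^*$. If irreducible representations $\pi_n$ satisfy $e_n\pi_n\ne0$ and $e'_n\pi_n\ne0$, then $z_n\approx_Cz'_n$ for some fixed $C$.*

*Proof.* The characters $\psi_{gz_n}$ and $\psi_{z'_n}$ agree on $g\Delta_n\Lambda\cap\Delta'_n\Lambda'$. The dual of an intersection of lattices is the sum of their duals, which gives the first assertion. For the second, irreducibility provides such a $g$, and we apply the remark after 2.3. ∎

**3.4** *Proof of 3.2: choice of the lattice.* Shrinking $\Lambda$ enlarges $e_n\pi$, so it is enough to treat arbitrarily small lattices of a convenient form.

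Let $A$ be a maximal split torus of $M$, and let $K_M$ be the stabilizer of a special point of its apartment in the extended building of $M$. Identify the cocharacter lattice $X$ of $A$ with a subgroup of $A$ by evaluation at $p$. The Cartan decomposition gives $M=K_MX\Omega$ with $\Omega$ compact.

The group $K_M$ consists of the integral points of a smooth affine model of $\mathbf M$ in which $A$ extends to a split torus [Ti, 3.3–3.5]. Every rational representation of $\mathbf M$ has a lattice stable under this model. We may therefore choose $\Lambda_{\mathfrak m}$ and the summands of $\Lambda_{\mathfrak q}$ to be $K_M$-stable and graded by the weights of $A$.

First choose $\Lambda_{\mathfrak q}$ with $B(I\Lambda_{\mathfrak q},\Lambda_{\mathfrak q})\subset p\mathbb Z_p$, and put $\Lambda^\sharp=I^{-1}\Lambda_{\mathfrak q}^*\supset\Lambda_{\mathfrak q}$. Then shrink $\Lambda_{\mathfrak m}$ until $\Lambda$ is small and
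$$[\Lambda_{\mathfrak m},\Lambda^\sharp]\subset p^2\Lambda_{\mathfrak q}.$$
By invariance of $B$, this implies $\frac12[y,Iy]_{\mathfrak m}\in\Lambda_{\mathfrak m}^*$ for $y\in\Lambda^\sharp$. Hence $\Psi(\Lambda^\sharp\times\Lambda_{\mathfrak m}^*)=\Lambda^*$. With $U_n=\exp(\Delta_n\Lambda^\sharp)$, Lemma 2.3 ii) gives
$$z_n+\Delta_n^{-1}\Lambda^*=U_n\cdot(z_n+\Lambda_{\mathfrak m}^*).\tag{3.5}$$

The elements of $U_n$ normalize $J_n$, by 2.2, and they fix $\chi_n$, by (3.5). They lie in the group $\exp\Delta_n(\Lambda_{\mathfrak m}\oplus\Lambda^\sharp)$, so they fall into at most $[\Lambda^\sharp:\Lambda_{\mathfrak q}]$ cosets of $J_n$. The group $K_M$ also commutes with $e_n$, and falls into a bounded number of cosets of $J_n$. Finally 3.3, (3.5) and 2.5 ii) show that
$$e_nge_n\ne0\ \Longrightarrow\ g\in U_nMU_n=U_nK_MX\Omega U_n.\tag{3.6}$$

**3.7** *Proof of 3.2: commuting operators.* Write $e=e_n$. For $a\in X$, decompose $\Lambda=\Lambda_a^+\oplus\Lambda_a^-$ according to whether the weight $\lambda$ of $A$ satisfies $|\lambda(a)|\le1$ or $|\lambda(a)|>1$. We claim that
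$$eae\cdot ege=eage\qquad\text{if }g\in M\text{ and }g^{-1}\Lambda_a^-\subset\Lambda.\tag{3.8}$$
Indeed, Hensel's lemma gives $J_n=\exp(\Delta_n\Lambda_a^+)\exp(\Delta_n\Lambda_a^-)$, and correspondingly $e=e^+e^-$. The group $M$ commutes with $\Delta_n$ and fixes $z_n$. Since $a\Lambda_a^+\subset\Lambda$ we have $eae^+=ea$, and the hypothesis on $g$ gives $e^-ge=ge$.

The weights of $A$ on $\mathfrak g$ cut $X$ into finitely many closed cones, each a finitely generated monoid. Let $l\ge1$ bound the numbers of generators. By (3.8), the map $a\mapsto eae$ is multiplicative on each cone. The image of a cone thus spans a commutative algebra with at most $l$ generators.

Fix $k$ with $p^k\omega^{-1}\Lambda\subset\Lambda$ for all $\omega\in\Omega$. Write an element of a cone in terms of its generators as $a=\prod a_i^{k_i}$, and put
$$a''=\prod a_i^{\min(k_i,k)},\qquad a'=a/a''.$$
If $|\lambda(a')|>1$, then $|\lambda(a'')|\ge p^k$. So (3.8) gives $ea\omega e=ea'e\cdot ea''\omega e$. The elements $a''\omega$ lie in a fixed compact subset of $M$, hence in finitely many cosets of $\exp\Lambda_{\mathfrak m}$.

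Together with (3.6), this shows that the Hecke algebra of $(J_n,\chi_n)$ is a sum of at most $S$ subspaces $x\mathcal Cy$. Here $\mathcal C$ is a commutative subalgebra with at most $l$ generators, and $S$ does not depend on $n$.

Let $m=\dim e\pi$, which is finite. By Burnside's theorem the Hecke algebra maps onto $\operatorname{End}(e\pi)$. A commutative algebra of $m\times m$ matrices with $l$ generators has dimension at most $m^{2-2^{1-l}}$ ([Be], [BZ1, 4.10]). Thus $m^2\le Sm^{2-2^{1-l}}$, and $m\le S^{2^{l-1}}$. ∎

## 4 Invariant distributions

For a lattice $L\subset\mathfrak g$ and an invariant distribution $\theta$ on $\mathfrak g$, put $c_\theta(\xi)=\theta(1_L\psi_{-\xi})$. This number depends only on $\xi+L^*$, and is invariant under the stabilizer of $L$ in $G$. For $\theta=\hat\mu_X$ it equals $\operatorname{vol}(L)\,\mu_X(\xi+L^*)$.

**Proposition 4.1.** *Given $L$, there are a neighborhood $\mathcal U$ of $0$ and a number $R$ with the following property. If $\theta$ is invariant and $c_\theta(\xi)=0$ whenever $\delta(\xi)\le R$, then $\theta$ vanishes on $\mathcal U$.*

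*Proof.* Let $\mathcal U_0$ be the set of elements with integral eigenvalues. It is invariant, open and closed. The functions $f_{Y,\xi}=1_{Y+L_0}\psi_\xi$ span $C_c^\infty(\mathfrak g)$. Put
$$\Phi(Y,\xi)=\max(\|Y\|,\delta(\xi)).$$

*Claim. There is $R_0$ such that an invariant distribution supported in $\mathcal U_0$ is zero if it kills all $f_{Y,\xi}$ with $\Phi(Y,\xi)\le R_0$.*

Suppose not. We obtain invariant distributions $\theta_n$ supported in $\mathcal U_0$ and pairs $(Y_n,\xi_n)$ with $\theta_n(f_{Y_n,\xi_n})\ne0$. We choose them so that $\Phi_n=\Phi(Y_n,\xi_n)$ is minimal for $\theta_n$, and then $\Phi_n\to\infty$. We may take $Y_n\in\mathcal U_0$. Choose $t_n\in F$ with $|t_n|=\Phi_n$.

Apply 2.4 and 2.3 i) to $\xi_n/t_n$. After conjugating the pairs by elements tending to $1$, we have
$$\xi_n=t_n(z_n+\beta_n),\qquad\beta_n\in\mathfrak m,\qquad\beta_n\to\beta,\qquad Y_n/t_n\to Y,$$
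for a separated sequence $(M,(z_n))$. The element $Y$ is nilpotent.

We show that $Y\in\mathfrak m$ and $[\beta,Y]=0$. Suppose that $W_n$, $[W_n,Y_n]$ and $[W_n,\xi_n]$ all tend to $0$. Then $k_n=\exp W_n$ multiplies $f_{Y_n,\xi_n}$ by $\psi(B(k_n\xi_n-\xi_n,Y_n))$, and invariance forces this scalar to be $1$. Expand $k_n$. The term of order $j\ge2$ is
$$-\tfrac1{j!}B\big(\operatorname{ad}(W_n)^{j-2}[W_n,\xi_n],[W_n,Y_n]\big),$$
and the sum of these terms tends to $0$. Therefore $B([W_n,\xi_n],Y_n)\in\mathbb Z_p$.

Choose scalars $s_n\to0$ with $|s_nt_n|\to\infty$. For $W\in\mathfrak q$, take $W_n=s_n(\operatorname{ad}\xi_n|\mathfrak q)^{-1}W$. This gives $B(W,Y)=0$, so $Y\in\mathfrak m$. For $W\in\mathfrak m$, take $W_n=s_nW/t_n$. This gives $B([W,\beta],Y)=0$, so $[\beta,Y]=0$.

Let $\beta=\beta_{\rm ss}+\beta_{\rm nil}$ be the Jordan decomposition. The commuting nilpotent elements $Y$ and $\beta_{\rm nil}$ lie in the nilradical of an $F$-parabolic subalgebra of the centralizer of $\beta_{\rm ss}$ in $\mathfrak m$. Hence some $h\in M$ fixes $\beta_{\rm ss}$ and makes both of them as small as we wish. Choose first $g_0\in G$ carrying into $\mathcal S$ a Cartan subalgebra of $\mathfrak m$ that contains $\beta_{\rm ss}$. For suitable $h$, the fixed element $g=g_0h$ then satisfies
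$$\Phi(gY_n,g\xi_n)\le\Phi_n/p.$$
The transform of $f_{Y_n,\xi_n}$ by $g$ is a linear combination of functions $f_{Y',\xi'}$ with $Y'-gY_n$ and $\xi'-g\xi_n$ bounded. All these pairs have $\Phi(Y',\xi')<\Phi_n$. This contradicts minimality and proves the claim.

By dilation we may assume that $L$ contains $L_0$ and the ball of radius $R_0$. There are finitely many sets $(Y+L_0)\cap\mathcal U_0$ with $\|Y\|\le R_0$, and they are compact open subsets of $L$. So there is $R$ such that every $1_{\mathcal U_0}f_{Y,\xi}$ with $\Phi(Y,\xi)\le R_0$ is a combination of functions $1_L\psi_{-\xi'}$ with $\delta(\xi')\le R$. Apply the claim to $1_{\mathcal U_0}\theta$. ∎

**Lemma 4.2.** *Let $(M,(z_n))$ be separated and let $f\in C_c^\infty(\mathfrak g)$. Put $f_n=f(\cdot-z_n)$ and $f^{\mathfrak m}(X)=\int_{\mathfrak q}f(X+v)\,dv$. Every orbit meeting the support of $f_n$ contains some $z_n+X$ with $X$ in a fixed bounded subset of $\mathfrak m$. For large $n$, and all regular semisimple $X$ in a given bounded subset of $\mathfrak m$,*
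$$\mu_{z_n+X}(f_n)=d_n^{-1/2}\,\mu^M_X(f^{\mathfrak m}).$$

*Proof.* Let $\mathcal C$ be a split lattice containing the support of $f$. The map of 2.3 i) is a bijection of $\mathcal C$ that preserves $f$, which gives the first assertion. By 2.5 ii), the elements $g$ with $g(z_n+X)\in z_n+\mathcal C$ are exactly the $\exp(y_n(v))m$ with $v\in\mathcal C_{\mathfrak q}$, $m\in M$ and $mX\in\mathcal C_{\mathfrak m}$. Near its base point, the measure on $G/M$ is $dy=d_n^{-1}dv$. Hence
$$\int_{G/T}f_n(g(z_n+X))\,dg=d_n^{-1}\int_{M/T}f^{\mathfrak m}(mX)\,dm.$$
Finally $|D(z_n+X)|=d_n|D_{\mathfrak m}(X)|$. ∎

**Definition 4.3.** A family of invariant distributions is *$L$-bounded* if for every $R$ there is $C$ such that, for all $\theta$ in the family and all $\xi,\xi'$ with $\delta(\xi),\delta(\xi')\le R$:

i) $|c_\theta(\xi)|\le C\,d(\xi)^{-1/2}$;

ii) if $c_\theta(\xi)$ and $c_\theta(\xi')$ are nonzero, then $\xi\approx_C\xi'$.

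**Proposition 4.4.** *Let $\mathcal U$ be as in 4.1. Every sequence in an $L$-bounded family has a subsequence for which*
$$\theta_n=\sum_{k=1}^m c_{k,n}\,\hat\mu_{X_{k,n}}\quad\text{on }\mathcal U,$$
*with $m$ fixed and the $c_{k,n}$ bounded.*

*Proof.* Take $R$ as in 4.1, and at least the diameter of $L^*$. Call a coset of $L^*$ a *box* if $\delta\le R$ on it. By 2.4 ii) and 4.3 ii), we can fix $C$ so that every box lies in one class of $\approx_C$, and all boxes with $c_{\theta_n}\ne0$ lie in a single class $\mathcal D_n$. The number of boxes in $\mathcal D_n$ is bounded. Along a subsequence they are indexed by a fixed finite set, and box $i$ stays at bounded distance from a separated sequence $z_{i,n}$.

Say that $i\sim j$ if $gz_{i,n}-z_{j,n}$ is bounded for some fixed $g\in G$. By 2.3 i) and 2.5 i), after passing to subsequences finitely many times, no orbit meets two boxes with inequivalent indices.

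Fix an equivalence class $E$ and one of its separated sequences $(M,(z_n))$. Along a subsequence, box $i\in E$ is conjugate to $z_n+\mathcal C_i$, where $\mathcal C_i$ is a fixed compact open set. For regular semisimple $X\in\mathfrak m$ put
$$v(X)=\big(\mu^M_X((1_{\mathcal C_i})^{\mathfrak m})\big)_{i\in E}\in\mathbb C^E.$$
Choose elements $X_k$ whose vectors $v(X_k)$ form a basis of the span of all $v(X)$. These data do not depend on $n$.

By 4.2, the values of any regular orbital integral on the boxes of $E$ form a vector in this span. By (H3), the same is true of the values of $c_{\theta_n}$. By 4.3 i), the latter vector is $O(d_n^{-1/2})$. Using 4.2 again, we find a combination of the $\hat\mu_{z_n+X_k}$, with bounded coefficients, that has the same values as $\theta_n$ on the boxes of $E$.

Since $v(X_k)\ne0$, the orbit of $z_n+X_k$ meets a box of $E$. It therefore lies in $\mathcal D_n$ and meets no box outside $E$. Adding these combinations over all classes $E$, we obtain a distribution with the same coefficients as $\theta_n$ on every box. Now apply 4.1. ∎

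## 5 Characters

We prove Theorem 1.3 together with its analogue for Lie algebras. For a fixed orbit the latter is a theorem of Herb [He].

**Theorem 5.1.** *The function $|D(Y)|^{1/2}\hat\mu_X(Y)$ is bounded on the set of all pairs of regular semisimple elements of $\mathfrak g$.*

**5.2** *Descent to a centralizer.* We treat two cases together.

(a) The element $s\in G$ is semisimple and compact modulo the center, and $\Theta$ runs through the characters of the irreducible representations with unitary central character. Put $s\star X=s\exp X$ and $\nabla=\operatorname{Ad}(s)^{-1}-1$.

(b) The element $s\in\mathfrak g$ is semisimple, and $\Theta$ runs through the $\hat\mu_X$. Put $s\star X=s+X$ and $\nabla=-\operatorname{ad}s$.

Write $\mathfrak g=\mathfrak g_s\oplus\mathfrak r$, the sum of the kernel and the image of $\nabla$. Let $\mathcal V\subset\mathfrak g_s$ consist of the elements whose eigenvalues have absolute value at most $\varepsilon$. For small $\varepsilon$, the function $|D(s\star Y)|$ is a constant multiple of $|D_{\mathfrak g_s}(Y)|$ on $\mathcal V$. Put $\theta(Y)=\Theta(s\star Y)$ on $\mathcal V$, and $\theta=0$ elsewhere. By (H1), this is a locally integrable function on $\mathfrak g_s$. It is invariant under the connected centralizer of $s$.

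**Proposition 5.3.** *For large $c$, the family of these $\theta$ is $L$-bounded on $\mathfrak g_s$, where $L=p^c(L_0\cap\mathfrak g_s)$.*

*Proof.* Representatives of the classes of Cartan subalgebras of $\mathfrak g_s$ are also Cartan subalgebras of $\mathfrak g$. Only finitely many groups $M$ arise from them in 2.4. Each such $M$, or its Lie algebra, contains $s$, so $\nabla$ preserves $\mathfrak m$ and the $\mathfrak q_o$.

For each such $M$ fix a split lattice $\Lambda^0$ whose summands are also split along $\mathfrak g_s\oplus\mathfrak r$. We require $\Lambda^0$ to agree with $L_0$ on $\mathfrak m\cap\mathfrak g_s$ and, in case (a), to be stable under $s$. Put
$$\Lambda=p^c\Lambda^0_{\mathfrak m}\oplus p^{-k}\Lambda^0_{\mathfrak q}=\Lambda_s\oplus\Lambda_{\mathfrak r}.$$
There is $b\ge1$, independent of $c$ and $k$, with $p^b\Lambda_{\mathfrak r}\subset\nabla\Lambda_{\mathfrak r}\subset p^{-b}\Lambda_{\mathfrak r}$. Fix $c$ so large that $L\subset\mathcal V$, that $\exp$ converges on $\Lambda_{\mathfrak m}$, and that $[\Lambda_{\mathfrak m},\Lambda]\subset p^{2b+2}\Lambda$. These conditions do not depend on $k$. By 2.2, for each $k$ and each separated sequence we then have $[\Lambda,\Lambda]_n\subset p^{2b+2}\Lambda$ for large $n$.

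Now let $\theta_n$ be a sequence in the family, coming from $\Theta_n$, and let $\xi_n\in\mathfrak g_s$ stay at bounded distance from one of the chosen Cartan subalgebras. By 2.4, applied in $\mathfrak g$, we may assume $\xi_n=z_n+O(1)$. The sequence $z_n$ is also separated in $\mathfrak g_s$, with the restricted operators $\Delta_n$. By 2.3 i), applied in $\mathfrak g_s$, we may assume that $\xi_n=z_n+\beta_n$ with $\beta_n\in\mathfrak m\cap\mathfrak g_s$ bounded.

*First step: shrinking the domain of integration.* Put $\Lambda_{\mathfrak q,s}=\Lambda\cap\mathfrak q\cap\mathfrak g_s$. For large $n$ we have $\Delta_n\Lambda_s\subset L$, and the dual of $\Delta_n\Lambda_s$ is $L^*+\Delta_n^{-1}\Lambda_{\mathfrak q,s}^*$. Fix $k$ so large that $\frac12[I^{-1}v,v]_{\mathfrak m}\in L^*$ for all $v\in\Lambda_{\mathfrak q,s}^*$.

By 2.3 ii), each $\xi_n+\Delta_n^{-1}v$ is conjugate to an element of $\xi_n+L^*$, by an element that stabilizes $L$. So $c_{\theta_n}$ is constant on $\xi_n+(\Delta_n\Lambda_s)^*$. Averaging over this set gives
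$$c_{\theta_n}(\xi_n)=\operatorname{vol}(\Delta_n\Lambda_s)\,a_n,\qquad a_n=\operatorname*{avg}_{Y\in\Lambda_s}\Theta_n(s\star\Delta_nY)\,\psi_{-\xi_n}(\Delta_nY).$$
The volume is $\asymp d(\xi_n)^{-1/2}$, with $d$ computed in $\mathfrak g_s$. For 4.3 i) it remains to bound $a_n$.

*Second step: spreading out to $\mathfrak g$.* For $W\in\Lambda_{\mathfrak r}$ and $Y\in\Lambda_s$, write the conjugate of $s\star\Delta_nY$ by $\exp(\Delta_nW)$ as $s\star\Delta_n\phi_n(W,Y)$. In both cases
$$\phi_n(W,Y)=\nabla W+Y+\rho_n(W,Y),$$
where the power series $\rho_n$ has coefficients in $p^{-b-1}[\Lambda,\Lambda]_n\subset p^{b+1}\Lambda$. By Hensel's lemma, $\phi_n$ is a bijection onto the lattice $\Lambda^\natural=\nabla\Lambda_{\mathfrak r}\oplus\Lambda_s$. It preserves normalized measures, and its inverse is Lipschitz uniformly in $n$.

Since $z_n\in\mathfrak g_s$, we have $\zeta_n(\nabla W)=0$. Therefore
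$$B(\xi_n,\Delta_nY)-\zeta_n(\phi_n(W,Y))=B(\beta_n,Y)-\zeta_n(\rho_n(W,Y)).$$
By 2.2, the right side is a power series with coefficients bounded uniformly in $n$. The invariance of $\Theta_n$ now gives
$$a_n=\operatorname*{avg}_{X\in\Lambda^\natural}\Theta_n(s\star\Delta_nX)\,\psi_{-z_n}(\Delta_nX)\,u_n(X).$$
Here $|u_n|=1$, and $u_n$ is invariant under a lattice $p^j\Lambda\subset\Lambda^\natural$ with $j$ independent of $n$. Increase $j$ so that $p^j\Lambda$ is small and $p^{j-1}\zeta_n([\Lambda,\Lambda]_n)\subset\mathbb Z_p$.

*Third step, case (a).* Write $\Theta_n=\Theta_{\pi_n}$. We have $a_n=\operatorname{tr}(\pi_n(s)\pi_n(\nu_n))$, where $\nu_n$ is a measure of total variation $1$ on $\exp(\Delta_n\Lambda)$. By the Campbell–Hausdorff estimate of 1.7 and the choice of $j$, we have $\nu_ne_n=\nu_n$, where $e_n$ is attached to $p^j\Lambda$.

The group generated by $s$, $\exp(\Delta_n\Lambda)$ and the center is relatively compact modulo the center. It therefore preserves a scalar product on $\pi_n$. The operator $\pi_n(s)\pi_n(\nu_n)$ has norm at most $1$, so
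$$|a_n|\le\dim e_n\pi_n.$$
This is bounded by Theorem 3.2. If $a_n\ne0$, then $e_n\pi_n\ne0$, so Lemma 3.3 gives 4.3 ii).

*Third step, case (b).* Write $\Theta_n=\hat\mu_{X_n}$. Then $a_n$ is the integral against $\mu_{X_n}$ of a function of absolute value at most $1$, supported in
$$Q_n=z_n+\Delta_n^{-1}(p^j\Lambda)^*.$$
The set $Q_n$ meets $O(d_n^{1/2})$ cosets of $L_0$. By 2.3 ii), each of these cosets is conjugate into $z_n+\mathcal C$, for a fixed lattice $\mathcal C$. By 4.2 and (H2), $\mu_{X_n}(z_n+\mathcal C)=O(d_n^{-1/2})$. Hence $a_n$ is bounded.

If $a_n\ne0$, the orbit of $X_n$ meets $Q_n$. Then $\xi_n\approx_CX_n$ for a fixed $C$, which gives 4.3 ii). ∎

**5.4** *Proof of 5.1.* We use induction on $\dim\mathfrak g$, the abelian case being clear. The absolute value of $|D(Y)|^{1/2}\hat\mu_X(Y)$ is unchanged by conjugating $Y$, by adding a central element to $Y$, and by replacing $(X,Y)$ with $(tX,t^{-1}Y)$.

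If it is unbounded along a sequence $(X_n,Y_n)$, we may thus assume that the $Y_n$ have norm $1$ and lie in $\mathfrak t\cap[\mathfrak g,\mathfrak g]$ for a fixed Cartan subalgebra $\mathfrak t$. We may also assume $Y_n\to s$. The limit $s$ is semisimple and noncentral.

By 5.3 and 4.4, the functions $Y\mapsto\hat\mu_{X_n}(s+Y)$ are, on a fixed neighborhood of $0$ in $\mathfrak g_s$, bounded combinations of a fixed number of Fourier transforms of orbital integrals of $\mathfrak g_s$. Evaluate at $Y_n-s$. The induction hypothesis for $\mathfrak g_s$ gives a contradiction. ∎

**5.5** *Proof of 1.3.* Suppose that i) fails along $(\pi_n,g_n)$. After conjugating and multiplying by central elements, we may assume that the $g_n$ lie in a compact subset of one maximal torus. Then along a subsequence $g_n=s\exp Y_n$, with $Y_n\in\mathfrak g_s$ regular and tending to $0$. Propositions 5.3 and 4.4, with Theorem 5.1 for $\mathfrak g_s$, show that $|D(g_n)|^{1/2}\Theta_{\pi_n}(g_n)$ is bounded along a subsequence. This proves i).

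For ii), let $P=MU$ be the parabolic subgroup for which $g$ contracts $U$ and is compact modulo the center in $M$. Casselman's formula [Ca] reads
$$|D(g)|^{1/2}\Theta_\pi(g)=|D_M(g)|^{1/2}\Theta_{r_P\pi}(g),$$
where $r_P$ is the normalized Jacquet functor. The length of $r_P\pi$ is bounded in terms of $G$ [BZ2, §2]. Each constituent has the form $\tau\otimes\nu$, where $\tau$ has unitary central character and $\nu$ is a positive unramified character. Casselman's criterion for temperedness gives $\nu(g)\le1$. Apply i) to the finitely many classes of Levi subgroups. ∎

**5.6** *Proof of 1.4.* We return to a general field $F$, with uniformizer $\varpi$. An unramified twist makes the central character unitary without changing $\dim\pi^{K_n}$. It is enough to treat large $n$, for which $K_n=\exp(\varpi^nL)$ with a fixed lattice $L$. Then
$$\dim\pi^{K_n}=\operatorname*{avg}_{K_n}\Theta_\pi\le C\operatorname*{avg}_{Y\in\varpi^nL}|D(Y)|^{-1/2}.$$
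The polynomial $D$ is homogeneous of degree $\dim\mathbf G-\operatorname{rk}\mathbf G$, and $|D|^{-1/2}$ is integrable on $L$. ∎

## 6 Symmetric spaces

**6.1** *Orbits of representations.* Choose the embedding of 1.7 so that $B$ is $\vartheta$-invariant. Write $\mathfrak g=\mathfrak h\oplus\mathfrak p$ for the eigenspace decomposition, and fix a lattice $L$ split along it. In this section put $L_a=p^aL$ and $K_a=\exp L_a$, for large $a$.

We use Howe's Kirillov theory ([Ho2, Theorem 1.1], [HC2, §17]) in the following form, valid for all $p$. On $K_{a+1}$, the character of an irreducible representation $\sigma$ of $K_a$ is a positive multiple of $\sum_\xi\psi_\xi\circ\log$, where $\xi$ runs through one $K_a$-orbit in $\mathfrak g/L_{a+1}^*$. Let $O_\sigma\subset\mathfrak g$ be the preimage of that orbit.

Inner products of such characters are sums of nonnegative terms. Consequently, two of these representations, or their conjugates, have a common constituent on a subgroup $\exp\Lambda$ where both formulas hold exactly when their orbits meet modulo the annihilator of $\Lambda$. The same applies when one of them is a character $\psi_\xi\circ\log$.

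Fix $K=K_c$ with $c$ large. In particular $K$ preserves the norm, and $\chi$ is trivial on $K_H=\exp(L_c\cap\mathfrak h)$.

**Proposition 6.2.** *Let $\mathfrak t$ be a Cartan subalgebra and let $R>0$. In an irreducible representation of $G$, the total multiplicity of the $K$-types $\sigma$ with $\operatorname{dist}(O_\sigma,\mathfrak t)\le R$ is bounded.*

*Proof.* Consider a sequence of balls of radius $R$ meeting $\mathfrak t$. By 2.4, along a subsequence they lie in $z_n+\Delta_n^{-1}\Lambda^*$, for a small lattice $\Lambda$ with $\Delta_n\Lambda\subset L_{c+1}$. Every $K$-type whose orbit meets the $n$-th ball then contains $(J_n,\chi_n)$. By 3.2, the total multiplicity attached to one ball is bounded. By 3.3, the balls that occur for a given irreducible representation lie in one class of $\approx_C$, with $C$ independent of the representation. By 2.4 ii), their number is bounded. ∎

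A Cartan subspace is a maximal subspace of $\mathfrak p$ consisting of commuting semisimple elements. Cartan subspaces are geometrically conjugate [KR], so by finiteness of Galois cohomology they form finitely many $H$-classes. Let $\mathcal A$ be the union of a set of representatives. Hensel's lemma gives $K=K_H\exp(L_c\cap\mathfrak p)$.

**Lemma 6.3.** *There is a compact set $\Omega\subset H$ such that, for every $\xi\in\mathfrak p$, some $h\in\Omega$ satisfies*
$$\operatorname{dist}(h\xi,\mathcal A)\le p^{-1}\operatorname{dist}(\xi,K\mathcal A).$$

*Proof.* Suppose $\|\xi-ka\|\le r$ with $a\in\mathcal A$ and $k=j\exp y$, where $j\in K_H$ and $y\in L_c\cap\mathfrak p$. The $\mathfrak h$-component $\sinh(\operatorname{ad}y)a$ of $\exp(y)a$ is then $O(r)$. Since $y$ is small, $[y,a]=O(r)$, and so $j^{-1}\xi-a=O(r)$. It therefore suffices, for each $\varepsilon>0$, to find a compact set in which some $h$ satisfies $\operatorname{dist}(h\xi,\mathcal A)\le\varepsilon\operatorname{dist}(\xi,\mathcal A)$.

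Suppose this fails for the $n$-th term of an exhaustion of $H$ by compact open sets, at a point $\xi_n$. Scale so that $\operatorname{dist}(\xi_n,\mathcal A)=1$. Apply 2.4 to a $\vartheta$-stable Cartan subalgebra containing the nearest Cartan subspace. The resulting $M$ is $\vartheta$-stable, and $z_n\in\mathfrak p$.

In 2.3 i) we have $y_n(v)\in\mathfrak h$ for $v\in\mathfrak q\cap\mathfrak p$. So there are $k_n\in H$ tending to $1$ with $k_n\xi_n=z_n+\beta_n$, and we may assume $\beta_n\to\beta$ in $\mathfrak m\cap\mathfrak p$.

Both Jordan components of $\beta$ lie in $\mathfrak p$. A normal $\mathfrak{sl}_2$-triple [KR] in the centralizer of $\beta_{\rm ss}$ in $\mathfrak m$ provides elements of $H\cap M$ that fix $\beta_{\rm ss}$ and contract $\beta_{\rm nil}$. Moreover $\beta_{\rm ss}$ and $\mathfrak z\cap\mathfrak p$ lie in one Cartan subspace. Hence a fixed $h\in H$ satisfies $\operatorname{dist}(hk_n\xi_n,\mathcal A)\le\varepsilon$ for large $n$. This is a contradiction. ∎

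**6.4** *Proof of 1.5.* Take $\Omega$ as in 6.3, and fix $a\ge c$ with $hL_a\subset L_c$ for all $h\in\Omega$. For a $K$-type $\sigma$ put $\delta(\sigma)=\operatorname{dist}(O_\sigma,\mathcal A)$. Let $R$ exceed the diameters of $L_{a+1}^*$ and of all $hL_{a+1}^*$ with $h\in\Omega$.

We claim that a nonzero $\ell\in\operatorname{Hom}_H(\pi,\chi)$ is nonzero on some $K$-type with $\delta(\sigma)\le R$. Otherwise, choose $\sigma\subset\pi$ with $\ell|_\sigma\ne0$ and $\delta(\sigma)>R$ minimal.

The functional $\ell$ is nonzero on some irreducible $K_a$-subrepresentation $\tau$ of $\sigma$. Then $\tau$ has a nonzero vector fixed by $\exp(L_a\cap\mathfrak h)$, so by 6.1 the set $O_\tau$ contains a point $\xi\in\mathfrak p$. Also $O_\tau\subset O_\sigma+L_{a+1}^*$, so $\operatorname{dist}(\xi,K\mathcal A)\le\delta(\sigma)$. Choose $h\in\Omega$ as in 6.3.

The functional $\ell$ is nonzero on $h\tau$. It is therefore nonzero on a $K$-type $\sigma'$ whose restriction to $hK_ah^{-1}$ contains the conjugate of $\tau$. By 6.1, $O_{\sigma'}$ meets $hO_\tau$. Being $K$-invariant, it meets $h\xi+hL_{a+1}^*$. Thus
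$$\delta(\sigma')\le\max(\delta(\sigma)/p,\,R)<\delta(\sigma).$$
This contradiction proves the claim.

The anti-involution $k\mapsto\vartheta(k)^{-1}$ preserves every double coset of $K_H$ in $K=K_H\exp(L_c\cap\mathfrak p)$. By Gelfand's criterion, $\dim\operatorname{Hom}_{K_H}(\sigma,\mathbb C)\le1$ for every irreducible $\sigma$. The claim now gives
$$\dim\operatorname{Hom}_H(\pi,\chi)\le\sum_{\delta(\sigma)\le R}\dim\operatorname{Hom}_K(\sigma,\pi).$$
Since $\mathcal A$ lies in finitely many Cartan subalgebras, the right side is bounded by 6.2. ∎
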